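\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Qch}{Qch}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\def\Escr{\mathcal{E}}
\def\Lscr{\mathcal{L}}
\def\Oscr{\mathcal{O}}
\def\Sscr{\mathcal{S}}
\def\Yscr{\mathcal{Y}}
\def\Gen{\mathsf{Gen}}
\def\Rel{\mathsf{Rel}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

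\title[Undecidability and the telescope conjecture]{Undecidability and the telescope conjecture for surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a smooth projective rational threefold for which no algorithm
decides whether a given object generates the derived category. On a product of
two curves of genus $\ge 2$ we show that membership in a thick subcategory is
undecidable. On all these varieties the (non-tensor) telescope conjecture fails.
\end{abstract}
\maketitle

\section{Introduction}
We work over an algebraically closed field $k$. In statements about algorithms
$k$ is the algebraic closure of a prime field, and an object of $D^b(\coh(X))$ is
given as a finite complex of finitely presented graded modules over a homogeneous
coordinate ring of $X$. We write $\langle E\rangle$ for the thick subcategory
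generated by $E$.

On a smooth affine variety $\langle E\rangle$ is determined by the support of $E$
\cite{NeemanChrom}, and on smooth projective curves these subcategories were
described by Elagin and Lunts \cite{EL}. In high dimension no such description can
be expected. Every finitely presented algebra is Morita equivalent to a universal
localization of a directed finite dimensional algebra \cite{NRS}, and the derived
category of the latter embeds in that of a smooth projective variety \cite{Orlov}.
This can be used to import the word problem, but the dimension of the variety
depends on the algebra. It is also of no direct use for surfaces, where a strong
restriction on Euler forms excludes most such embeddings \cite{BR}.

We show that the word problem is already present in dimension two, and that the
construction responsible for this also produces exotic smashing subcategories.

A localizing subcategory of a compactly generated triangulated category is
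\emph{smashing} if its inclusion has a right adjoint which preserves direct sums.
The \emph{telescope conjecture} for the category asserts that every smashing
subcategory is generated by compact objects of the ambient category. For
$D(X):=D_{\Qch}(\Oscr_X)$ it holds if $X$ is affine and noetherian
\cite{NeemanChrom} or if $X=\mathbb{P}^1$ \cite{KSt}, and it holds on any variety
if only tensor ideals are considered \cite{AJS}. It is also true for hereditary
rings \cite{KSv}. Keller's counterexample \cite{Keller} is a non-noetherian
commutative ring. We prove the following.

\begin{theorem}[see \S\ref{sec:proof}]\label{th:main}\strut
\begin{enumerate}
\item Let $X=C_1\times C_2$ where $C_1,C_2$ are smooth projective curves of genus
$\ge 2$. No algorithm decides, for given $E\in D^b(\coh(X))$, whether
$\Oscr_X\in\langle E\rangle$. The telescope conjecture fails for $D(X)$.
\item There is a smooth projective rational threefold $X$ such that no algorithm
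decides, for given $E\in D^b(\coh(X))$, whether $\langle E\rangle=D^b(\coh(X))$,
and none decides whether $\langle E\rangle$ is admissible. The telescope
conjecture fails for $D(X)$.
\end{enumerate}
\end{theorem}

The threefold is obtained from $\mathbb{P}^3$ by blowing up points and lines which
lie on one smooth quadric. On curves membership and generation are decidable
(Appendix \ref{sec:curves}), so the dimension in the first assertion of (1) is
optimal. Our argument falls short of deciding the generation problem on surfaces,
and it says nothing about projective spaces.

The proof also gives the following complement to the results of Manolescu and
Rozenblyum \cite{MR} on decision problems for semifree DG-algebras.

\begin{corollary}\label{cor:smooth}
No algorithm decides whether a given finite dimensional DG-algebra is smooth.
\end{corollary}

\section{Preliminaries on localizations and retracts}\label{sec:prelims}
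Modules are left modules, and $(-)^\perp$ is the right orthogonal with respect to
all shifts. If $E$ is a compact object in a compactly generated triangulated
category, then $\langle E\rangle$ consists of all compact objects if and only if
$E^\perp=0$ \cite{NeemanLoc}. A localizing subcategory generated by one object has
an inclusion with a right adjoint, and it is smashing if and only if its
orthogonal is closed under direct sums \cite{Krause}.

Let $\Lambda$ be a finite dimensional algebra and let $\Sigma$ be a finite set of
maps between finitely generated projective $\Lambda$-modules. A module $N$ is
\emph{$\Sigma$-local} if $\Hom(\sigma,N)$ is bijective for all $\sigma\in\Sigma$.
Such modules are closed under kernels, cokernels, extensions, sums and products.
Put $E_\Sigma=\bigoplus_{\sigma\in\Sigma}\cone\sigma\in\Perf(\Lambda)$.

\begin{lemma}\label{lem:local}
A complex belongs to $E_\Sigma^\perp\subset D(\Lambda)$ if and only if all its
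cohomology modules are $\Sigma$-local. Hence
$\langle E_\Sigma\rangle=\Perf(\Lambda)$ if and only if there is no nonzero
$\Sigma$-local module.
\end{lemma}
\begin{proof}
For $P$ projective, $\Hom(P,-)$ commutes with taking cohomology. This gives the
first claim, and the second follows from the criterion just recalled.
\end{proof}

Let $X$ be a smooth projective variety, let $\Escr\in D^b(\coh(X))$, and let $B$ be
a DG-algebra quasi-isomorphic to $\REnd_X(\Escr)^\circ$. Then $D(B)$ is equivalent
to the localizing subcategory of $D(X)$ generated by $\Escr$, with $B$
corresponding to $\Escr$ \cite{KellerDG}. We identify these two categories. The
next notion is weaker than an embedding of $D(\Lambda)$, and this is what allows
us to bypass the obstruction in \cite{BR}.

\begin{definition}\label{def:occurs}
We say that $\Lambda$ \emph{occurs in $X$} if for some $\Escr$ and $B$ as above
there are morphisms of DG-algebras $\Lambda\to B\to\Lambda$ whose composition is
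the identity.
\end{definition}

In this situation extension of scalars gives functors
\[
\Phi:D(\Lambda)\to D(B)\subset D(X),\qquad \rho:D(B)\to D(\Lambda).
\]
They preserve sums and compact objects, and $\rho\Phi\cong\operatorname{id}$.

\begin{lemma}\label{lem:transfer}
Assume that $\Lambda$ occurs in $X$.
\begin{enumerate}
\item For $E,F\in\Perf(\Lambda)$ we have $F\in\langle E\rangle$ if and only if
$\Phi F\in\langle\Phi E\rangle$.
\item If the telescope conjecture fails for $D(\Lambda)$ then it fails for $D(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply $\Phi$ in one direction and $\rho$ in the other.

For (2), let $\Sscr\subset D(\Lambda)$ be smashing. It is generated by one object,
namely the image of $\Lambda$ under the right adjoint of its inclusion. Hence so is
the localizing subcategory $\Sscr'\subset D(X)$ generated by $\Phi\Sscr$. The right
adjoint $\Psi$ of $\Phi:D(\Lambda)\to D(X)$ preserves sums, since $\Phi$ preserves
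compact objects. So $\Sscr'^\perp=\Psi^{-1}(\Sscr^\perp)$ is closed under sums, and
$\Sscr'$ is smashing.

Suppose that $\Sscr'$ is generated by compact objects $K_\lambda$ of $D(X)$. These
lie in $D(B)$ and are compact there. The objects $\rho K_\lambda$ are compact and
lie in $\Sscr$, and the localizing subcategory they generate contains
$\rho\Phi\Sscr$. Hence they generate $\Sscr$.
\end{proof}

\begin{remark}\label{rem:effective}
For fixed $\Lambda$, $X$ and $\Phi$ the object $\Phi E_\Sigma$ can be computed from
$\Sigma$. Indeed, represent the images of the indecomposable projectives by
complexes $F_v$. Choose quasi-isomorphisms $F'_v\to F_v$ such that the images of a
basis of the maps between these projectives are represented by chain maps
$F'_v\to F_{v'}$. This is a finite amount of data. Any $\Phi(\sigma)$ is
represented by a matrix of linear combinations of these chain maps, and we take
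its cone.
\end{remark}

\section{Geometric realization of a configuration algebra}\label{sec:config}
Let $I,J$ be finite sets and let $\Gamma\subset I\times J$. We think of $I$ as a
set of points, of $J$ as a set of lines, and of $\Gamma$ as incidence. The
\emph{configuration algebra} $\Lambda_\Gamma$ is given by the quiver with vertices
$I\sqcup\{o\}\sqcup J$, arrows
\[
i\xrightarrow{\ \alpha_i\ }o\xrightarrow{\ \beta_j\ }j\qquad(i\in I,\ j\in J),
\]
and relations $\beta_j\alpha_i=0$ for $(i,j)\in\Gamma$. The opposite of a
configuration algebra is again one, with $I$ and $J$ exchanged.

We also need $\widetilde\Lambda=\Lambda_I\otimes\Lambda_J$, where $\Lambda_I$ and
$\Lambda_J$ are the path algebras of the star quivers $(i\to o)_{i\in I}$ and
$(o\to j)_{j\in J}$. Its quiver is obtained from that of $\Lambda_\Gamma$ by adding
a vertex $(i,j)$ and arrows $i\to(i,j)\to j$ for every $(i,j)\in I\times J$. Its
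relations say that this path equals $\beta_j\alpha_i$.

For both algebras we regard a module as a representation $(N_v)_v$ of the quiver,
and we write $P_v$ for the projective module with $\Hom(P_v,N)=N_v$.

\begin{proposition}\label{prop:threefold}
There is a smooth projective rational threefold $X$ with a strong exceptional
collection whose direct sum $\Escr$ satisfies
$\End_X(\Escr)^\circ\cong\Lambda_\Gamma$.
\end{proposition}
\begin{proof}
We blow up intersecting rational curves, as Kuznetsov did with two curves in
\cite{Kuznetsov}. On a smooth quadric in $\mathbb{P}^3$ choose distinct lines
$(c_i)_{i\in I}$ in one ruling and distinct lines $(\ell_j)_{j\in J}$ in the other.
Blow up the points $c_i\cap\ell_j$ for $(i,j)\in\Gamma$, and then the strict
transforms of the $\ell_j$. Call the result $Y$, and let $D_j\subset Y$ be the
exceptional divisor over $\ell_j$. The strict transforms of the $c_i$ in $Y$, for
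which we keep the same notation, are disjoint smooth rational curves. The curve
$c_i$ is disjoint from $D_j$ if $(i,j)\in\Gamma$, and meets it transversally in one
point otherwise. Let $\pi:X\to Y$ be the blow-up of the $c_i$, with exceptional
divisors $F_i$. Consider
\[
U_i=\Oscr_{F_i}(F_i)[-1],\qquad \Oscr_X,\qquad V_j=L\pi^*\Oscr_{D_j}.
\]

If $D$ is the exceptional divisor over a smooth rational curve in a threefold, then
$R\Gamma(\Oscr_D)=k$ and $R\Gamma(\Oscr_D(D))=0$. It follows that the $U_i$ and the
$V_j$ are exceptional, that $\RHom(\Oscr_X,V_j)=k$, and that
$\RHom(V_j,\Oscr_X)=0$. Distinct $U_i$ have disjoint supports, as do distinct
$V_j$. We have $R\pi_*U_i=0$, and the derived dual of $U_i$ is $\Oscr_{F_i}$. Hence
for $G\in D^b(\coh(Y))$ we obtain, naturally in $G$,
\[
\RHom(L\pi^*G,U_i)=0,\qquad
\RHom(U_i,L\pi^*G)=R\Gamma(Y,G\overset{L}{\otimes}\Oscr_{c_i}).
\]
Apply this to the map $\Oscr_Y\to\Oscr_{D_j}$. We find $\RHom(U_i,\Oscr_X)=k$.
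Moreover $\RHom(U_i,V_j)$ is zero for $(i,j)\in\Gamma$, and otherwise it is one
dimensional and spanned by the composition $U_i\to\Oscr_X\to V_j$. So we have a
strong exceptional collection described by the quiver with relations of
$\Lambda_\Gamma$. Exchanging $I$ and $J$ gives the opposite algebra as well.
\end{proof}

\begin{proposition}\label{prop:surface}
Let $C_1,C_2$ be smooth projective curves of genus $\ge2$. Then
$\widetilde\Lambda$ occurs in $C_1\times C_2$, in such a way that
$\Phi P_o=\Oscr_{C_1\times C_2}$.
\end{proposition}
\begin{proof}
Choose pairwise non-isomorphic line bundles $(\Lscr_v)_{v\in I\sqcup\{o\}}$ of
degree zero on $C_1$, with $\Lscr_o=\Oscr_{C_1}$. Their $\Ext$-algebra is
$S\oplus V$, where $S=k^{I\sqcup\{o\}}$ is in degree zero and $V$ is in degree one.
Consider a strictly unital minimal $A_\infty$-model over $S$ \cite{Lefevre}. Any
operation $m_r$ applied to elements of $V$ lands in degree two and so vanishes.
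Hence $\REnd(\bigoplus_v\Lscr_v)$ is quasi-isomorphic over $S$ to the square zero
extension $S\oplus V$ with zero differential. Shifting the individual $\Lscr_v$
only changes the grading on $V$.

By Riemann--Roch $\Ext^1(\Lscr_v,\Lscr_{v'})\neq0$ for all $v,v'$. Put
$\Escr_1=\Lscr_o\oplus\bigoplus_{i\in I}\Lscr_i[1]$ and choose nonzero maps
$\Lscr_o\to\Lscr_i[1]$. Then $\REnd(\Escr_1)^\circ$ is quasi-isomorphic to a square
zero extension $B_1=S\oplus V_1$, in which $S$ and the chosen maps span a copy of
$\Lambda_I$. The span of the chosen maps has a complement in the graded
$S$-bimodule $V_1$. This complement is an ideal since $V_1^2=0$, and the quotient
by it is $\Lambda_I$. So $\Lambda_I$ is a retract of $B_1$.

In the same way, using the shift $[-1]$, we find $\Escr_2$ on $C_2$ and a
corresponding $B_2$ which has $\Lambda_J$ as a retract. By the K\"unneth formula
$\REnd(\Escr_1\boxtimes\Escr_2)^\circ$ is quasi-isomorphic to $B_1\otimes B_2$, and
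this has $\widetilde\Lambda$ as a retract.
\end{proof}

We now choose $\Gamma$. The next lemma combines the three vertex construction of
\cite{NRS} with von Staudt's encoding of multiplication by collinearity (see
\cite{KPY} for its noncommutative form). Note that any matrix of linear
combinations of paths, acting between finite sums of the spaces $N_v$, is of the
form $\Hom(\sigma,N)$ for a map $\sigma$ between finitely generated projectives. So
we may specify $\Sigma$ by listing the matrices which are to be bijective.

\begin{lemma}\label{lem:encode}
Let $M$ be a finitely presented monoid and put $R=k[M]$. There are $I,J,\Gamma$
such that the following holds both for $\Lambda=\Lambda_\Gamma$ and for
$\Lambda=\widetilde\Lambda$.
\begin{enumerate}
\item There are a finite set $\Sigma$ and an exact equivalence $W\mapsto N(W)$ from
$R$-modules to $\Sigma$-local $\Lambda$-modules. Each $N(W)_v$ is naturally a
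finite power of $W$, and $N(W)_o=W^3$.
\item Given $r\in R$, as a polynomial in the generators, one can compute a map
$\sigma_r$ between finitely generated projectives such that $\Hom(\sigma_r,N(W))$
is bijective if and only if $r$ acts bijectively on $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
After introducing generators for the subwords of the relations, we may present $M$
by a finite set $\Gen$ of generators, containing a symbol $1$ for the unit, and a
finite set $\Rel$ of triples $(g,f,h)$ standing for the relations $gf=h$. We include
the triples $(1,f,f)$ and $(f,1,f)$ for all $f\in\Gen$. Put
\[
I=\Gen\times\{01,12,02\},\qquad J=\{0,1,2\}\sqcup\Rel.
\]
The point $(f,st)$ is incident with the element of $\{0,1,2\}$ different from $s$
and $t$. The line $(g,f,h)$ is incident with $(f,01)$, $(g,12)$ and $(h,02)$. There
are no other incidences.

For $\Lambda=\Lambda_\Gamma$ we let $\Sigma$ express the bijectivity of the
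following maps:
\begin{align}
(\beta_0,\beta_1,\beta_2)&:N_o\to N_0\oplus N_1\oplus N_2,\label{eq:frame}\\
\beta_s\alpha_{(f,st)}&:N_{(f,st)}\to N_s&&\text{for }(f,st)\in I,\label{eq:points}\\
(\beta_0,\beta_1,\beta_q)&:N_o\to N_0\oplus N_1\oplus N_q&&\text{for }q\in\Rel,\label{eq:lines}\\
\beta_t\alpha_{(1,st)}&:N_{(1,st)}\to N_t&&\text{for }st=01,12.\label{eq:units}
\end{align}
Let $N$ be $\Sigma$-local. Identify $N_o$ with $N_0\oplus N_1\oplus N_2$ by
\eqref{eq:frame}, and $N_{(f,st)}$ with $N_s$ by \eqref{eq:points}. The incidences
with the lines $0,1,2$ say that
\[
\alpha_{(f,st)}(n)=n-f_{st}(n)
\]
for a linear map $f_{st}:N_s\to N_t$. Let $q=(g,f,h)$. By \eqref{eq:lines} the
restriction of $\beta_q$ to $N_2$ is bijective. Using it to identify $N_q$ with
$N_2$ we get $\beta_q=(l_0,l_1,1)$. The three incidences with $q$ now read
\[
l_0=l_1f_{01},\qquad l_1=g_{12},\qquad l_0=h_{02}.
\]
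They determine $l_0,l_1$ and impose the single condition $g_{12}f_{01}=h_{02}$.

By \eqref{eq:units} we may use $1_{01}$ and $1_{12}$ to identify $N_0,N_1,N_2$ with
one space $W$. The triples $(1,f,f)$ and $(f,1,f)$ give $f_{01}=f_{02}=f_{12}$. The
remaining triples say that these operators make $W$ into an $R$-module. Conversely
the same formulas define a $\Sigma$-local module $N(W)$ for any $R$-module $W$. All
identifications were natural, so this proves (1) for $\Lambda_\Gamma$.

For $\Lambda=\widetilde\Lambda$ we require in addition that $0\to N_{(i,j)}$ be
bijective for $(i,j)\in\Gamma$, and that $N_i\to N_{(i,j)}$ be bijective for
$(i,j)\notin\Gamma$. Forgetting the spaces $N_{(i,j)}$ is an equivalence from the
$\widetilde\Lambda$-modules satisfying these additional conditions to
$\Lambda_\Gamma$-modules. So (1) follows from the previous case.

For (2) we use Higman's linearization. The matrices
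\[
\begin{pmatrix}a+bc&0\\0&1\end{pmatrix}\quad\text{and}\quad
\begin{pmatrix}a&b\\-c&1\end{pmatrix}
\]
differ by elementary row and column operations. Repeating this step we compute
matrices $A_f\in M_m(k)$, $f\in\Gen$, such that $r$ is bijective on $W$ if and only
if $A=\sum_fA_ff$ is bijective on $W^m$. Write $\alpha_f$ for $\alpha_{(f,01)}$ and
let $\sigma_r$ correspond to
\begin{gather*}
\bigoplus_{f\in\Gen}N_{(f,01)}^m\to N_1^m\oplus\bigoplus_{f\neq1}N_0^m,\\
(n_f)_f\mapsto\Bigl(\sum_fA_f\beta_1\alpha_fn_f,\
(\beta_0\alpha_fn_f-\beta_0\alpha_1n_1)_{f\neq1}\Bigr).
\end{gather*}
On $N(W)$ this map is $(n_f)_f\mapsto(-\sum_fA_ffn_f,(n_f-n_1)_{f\ne1})$. It is
bijective exactly when $A$ is.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}
As in \cite{Keller}, the failure of the telescope conjecture will come from a
nonzero idempotent ideal in the radical of a local ring. We need the idempotence to
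follow from a single equation. Such an equation was used by S\k{a}siada and Cohn
\cite{SC}. The ring below is a chain domain of the kind introduced by Dubrovin
\cite{Dubrovin}, and we include the short construction.

\begin{lemma}\label{lem:chain}
There is a local $k$-algebra $T$ with residue field $k$, containing elements
$x,y,z$ such that $x=yx^2z$ and $x$ is a nonzero element of the maximal ideal.
\end{lemma}
\begin{proof}
Let $H$ be the group of maps $t\mapsto2^nt+c$ of the real line, with
$n\in\mathbb{Z}$ and $c\in\mathbb{Z}[1/2]$. The point $\theta=\sqrt2/3$ has trivial
stabilizer in $H$. Hence $H_+=\{h\in H\mid h(\theta)\ge\theta\}$ is a monoid with no
invertible element other than $1$. It contains
\[
x(t)=t+1,\qquad y(t)=t/4+1/2,\qquad z(t)=4t,
\]
and $x=yx^2z$. Taking the coefficient of $1$ defines an algebra map
$\varepsilon:k[H_+]\to k$. Put $U=\varepsilon^{-1}(k^\times)$.

Any nonzero $f\in k[H]$ can be written as $uh$ with $u\in U$ and $h\in H$: take for
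$h$ the element of the support of $f$ for which $h^{-1}(\theta)$ is largest.
Moreover $k[H]$ is a skew Laurent polynomial ring over a commutative domain, so it
is a right Ore domain. Thus for $0\ne f\in k[H_+]$ and $s\in U$ we have $ff'=ss'$
with $f',s'\in k[H]$ nonzero. Write $f'=uh$ and $s'h^{-1}=u'h'$ as above. Then
$fu=su'h'$. As $su'\in U$, the element $h'$ is in the support of $fu$, so that
$h'\in H_+$. This shows that $U$ is a right Ore set in the domain $k[H_+]$.

Put $T=k[H_+]U^{-1}$. The map $\varepsilon$ extends to $T$, and every element
outside its kernel is invertible. Finally $x\neq0$ and $\varepsilon(x)=0$.
\end{proof}

By the Novikov--Boone theorem \cite[Chapter 12]{Rotman} there is a finitely
presented group $G$ with unsolvable word problem. It is necessarily infinite. We fix
the free product of monoids
\[
M=G*\langle a,b,x,y,z\mid x=yx^2z\rangle
\]
and put $R=k[M]$. Let $\Lambda$ be either of the two algebras attached to $M$ by
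Lemma \ref{lem:encode}. For a word $w$ in the generators of $G$ put
\[
r_w=a(w-1)b\in R,\qquad E_w=E_{\Sigma\cup\{\sigma_{r_w}\}}\in\Perf(\Lambda).
\]

\begin{lemma}\label{lem:word}
If $w=1$ in $G$ then $\langle E_w\rangle=\Perf(\Lambda)$. Otherwise
$P_o\notin\langle E_w\rangle$, and $\langle E_w\rangle$ is not admissible in
$\Perf(\Lambda)$.
\end{lemma}
\begin{proof}
If $w=1$ then $r_w=0$ is not bijective on any nonzero module, and we conclude by
Lemmas \ref{lem:local} and \ref{lem:encode}.

Assume $w\neq1$ and let $W$ be a countably infinite direct sum of copies of $k[G]$.
Both $W$ and $(w-1)W$ have countably infinite dimension, so there are linear maps
$a,b:W\to W$ with $a(w-1)b=\operatorname{id}$. Letting $x,y,z$ act as zero we make
$W$ into an $R$-module. Then $N(W)\in E_w^\perp$ while
$\Hom(P_o,N(W))=W^3\neq0$. Hence $P_o\notin\langle E_w\rangle$.

If $\langle E_w\rangle$ were admissible there would be a distinguished triangle
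$K\to P_o\to K'\to$ in $\Perf(\Lambda)$ with $K\in\langle E_w\rangle$ and
$K'\in E_w^\perp$. Every map $P_o\to N(W)$ would factor through $K'$, and hence
through $H^0(K')$. By Lemmas \ref{lem:local} and \ref{lem:encode} we have
$H^0(K')=N(W')$ for a finite dimensional $R$-module $W'$. So every element of $W$
would lie in a finite dimensional submodule. This is impossible as $G$ is infinite.
\end{proof}

\begin{lemma}\label{lem:telescope}
The telescope conjecture fails for $D(\Lambda)$.
\end{lemma}
\begin{proof}
Since $x=(yx)(xz)$, the ideal $RxR$ is idempotent. So the $R$-modules killed by $x$
are closed under extensions, and clearly also under kernels, cokernels, sums and
products. Let $\Yscr\subset D(\Lambda)$ consist of the complexes all of whose
cohomology modules are of the form $N(W)$ with $xW=0$. By Lemma \ref{lem:encode} it
is a triangulated subcategory closed under sums and products.

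A full subcategory of a presentable $\infty$-category which is closed under limits
and filtered colimits is reflective \cite{RS}. So the inclusion of $\Yscr$ has a
left adjoint. Its kernel $\Sscr$ satisfies $\Sscr^\perp=\Yscr$, and $\Sscr$ is
smashing because $\Yscr$ is closed under sums.

Let $T$ be as in Lemma \ref{lem:chain}. Define $R\to T$ by sending $x,y,z$ to the
elements of the same name, and $a$, $b$ and all of $G$ to $1$. This makes $T$ and
its residue field $k$ into $R$-modules, with $N(k)\in\Yscr$ and $N(T)\notin\Yscr$.

Let $K\in\Sscr$ be compact in $D(\Lambda)$, and represent it by a bounded complex of
finitely generated projectives. By Lemma \ref{lem:encode}(1),
$Q=\Hom^\bullet_\Lambda(K,N(R))$ is a bounded complex of finitely generated free
right $R$-modules, and
\[
\RHom_\Lambda(K,N(W))=Q\otimes_RW
\]
for every $W$. As $N(k)\in\Sscr^\perp$, the complex $Q\otimes_Rk$ is acyclic. Since
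$T$ is local, Nakayama's lemma shows that $Q\otimes_RT$ is acyclic too. Thus $N(T)$
is orthogonal to all compact objects which lie in $\Sscr$, but not to $\Sscr$. So
these objects do not generate $\Sscr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
For (1) take $\Lambda=\widetilde\Lambda$, which occurs in $X=C_1\times C_2$ by
Proposition \ref{prop:surface}. By Lemmas \ref{lem:transfer}(1) and \ref{lem:word},
\[
\Oscr_X=\Phi P_o\in\langle\Phi E_w\rangle\iff w=1\text{ in }G.
\]
The object $\Phi E_w$ is computable from $w$ by Lemma \ref{lem:encode}(2) and Remark
\ref{rem:effective}. So an algorithm for the left hand side would solve the word
problem in $G$.

For (2) take $\Lambda=\Lambda_\Gamma$ and let $X$ be as in Proposition
\ref{prop:threefold}. Now $\Lambda$ occurs in $X$ with $B=\Lambda$, and $\Phi$
identifies $\Perf(\Lambda)$ with an admissible subcategory of $D^b(\coh(X))$. Fix an
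object $K$ which generates its right orthogonal, for example the projection of a
generator of $D^b(\coh(X))$. The projection onto $\Perf(\Lambda)$ kills $K$, so
$K\oplus\Phi E_w$ generates $D^b(\coh(X))$ if and only if $E_w$ generates
$\Perf(\Lambda)$. Likewise $\langle\Phi E_w\rangle$ is admissible in $D^b(\coh(X))$
if and only if $\langle E_w\rangle$ is admissible in $\Perf(\Lambda)$. By Lemma
\ref{lem:word} both conditions are equivalent to $w=1$, so both are undecidable.

In either case the statement about the telescope conjecture follows from Lemmas
\ref{lem:transfer}(2) and \ref{lem:telescope}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
The endomorphism complex $A_w$ of the complex of projectives $E_w$ is a finite
dimensional DG-algebra which is computable from $w$, and
$\Perf(A_w^\circ)\cong\langle E_w\rangle$. If $w=1$ then $A_w^\circ$ is Morita
equivalent to the directed algebra $\Lambda$, so it is smooth. Conversely, if $A_w$
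is smooth then $\langle E_w\rangle$ has a strong generator. It is then saturated by
\cite[Theorem 1.3]{BVdB}, and hence admissible in $\Perf(\Lambda)$. By Lemma
\ref{lem:word} this forces $w=1$.
\end{proof}

\appendix
\section{The case of curves}\label{sec:curves}
The statement below is an algorithmic form of the description of thick
subcategories in \cite{EL}. We give the argument since it shows that the
undecidability in Theorem \ref{th:main} does not occur in dimension one.

\begin{lemma}
Let $C$ be a smooth projective curve. There is an algorithm which decides, for given
$E,F\in D^b(\coh(C))$, whether $F\in\langle E\rangle$. In particular it is decidable
whether $E$ generates $D^b(\coh(C))$.
\end{lemma}
\begin{proof}
We use the standard algorithms for computing $\Hom$-spaces, kernels, cokernels and
torsion subsheaves. Every object of $D^b(\coh(C))$ is a sum of shifts of torsion
sheaves and vector bundles. So we may assume that $F$ is a sheaf, and replace $E$ by
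a finite list of nonzero sheaves of these two kinds. A thick subcategory which
contains the source and target of a map of sheaves also contains its kernel, image
and cokernel.

If the list has only torsion sheaves, then $F\in\langle E\rangle$ if and only if the
support of $F$ is contained in that of $E$. If it has both a torsion sheaf and a
bundle $V$, then $\langle E\rangle$ contains some $\Oscr_p$ and hence all $V(np)$.
These have zero orthogonal in $D(C)$, so $\langle E\rangle=D^b(\coh(C))$.

Assume that the list has only bundles. If there is a nonzero map $f$ between two
different members, replace both of them by the nonzero sheaves among $\ker f$,
$\im f$, $\coker f$. If a member has a non-scalar endomorphism, subtract an
eigenvalue to obtain a nonzero endomorphism $f$ with nonzero kernel, and replace this
member by $\ker f$ and $\im f$. Neither step changes $\langle E\rangle$. If torsion
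appears we are done by the previous paragraph. Otherwise the sum of the squares of
the ranks decreases. So we arrive at bundles $V_1,\ldots,V_n$ with $\End(V_i)=k$ and
$\Hom(V_i,V_j)=0$ for $i\ne j$.

The iterated extensions of the $V_i$ form an exact abelian subcategory of $\coh(C)$
whose simple objects are the $V_i$ \cite{Ringel}. They are therefore exactly the
sheaves in $\langle E\rangle$. If $F\neq0$, look for a nonzero map $f:V_i\to F$. If
there is none, or if the one found is not injective, then
$F\notin\langle E\rangle$. Otherwise $F\in\langle E\rangle$ if and only if
$\coker f\in\langle E\rangle$, and the rank has dropped.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AJS} L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez, and M.~J. Souto Salorio,
\emph{Bousfield localization on formal schemes}, J. Algebra \textbf{278} (2004), 585--610.
\bibitem{BR} P.~Belmans and T.~Raedschelders, \emph{Embeddings of algebras in derived
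categories of surfaces}, Proc. Amer. Math. Soc. \textbf{145} (2017), 2757--2770.
\bibitem{BVdB} A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of
functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.
\bibitem{Dubrovin} N.~I. Dubrovin, \emph{Chain domains}, Vestnik Moskov. Univ. Ser. I
Mat. Mekh. (1980).
\bibitem{EL} A.~Elagin and V.~A. Lunts, \emph{Thick subcategories on curves}, Adv. Math.
\textbf{378} (2021), 107525.
\bibitem{KellerDG} B.~Keller, \emph{Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{27} (1994), 63--102.
\bibitem{Keller} B.~Keller, \emph{A remark on the generalized smashing conjecture},
Manuscripta Math. \textbf{84} (1994), 193--198.
\bibitem{Krause} H.~Krause, \emph{Localization theory for triangulated categories},
Triangulated categories, London Math. Soc. Lecture Note Ser., vol.~375, 2010, pp.~161--235.
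\bibitem{KSt} H.~Krause and G.~Stevenson, \emph{The derived category of the projective
line}, Spectral structures and topological methods in mathematics, EMS, 2019.
\bibitem{KSv} H.~Krause and J.~\v{S}\v{t}ov\'i\v{c}ek, \emph{The telescope conjecture for
hereditary rings via Ext-orthogonal pairs}, Adv. Math. \textbf{225} (2010), 2341--2364.
\bibitem{KPY} L.~K\"uhne, R.~Pendavingh, and G.~Yashfe, \emph{Von Staudt constructions for
skew-linear and multilinear matroids}, Comb. Theory \textbf{3} (2023).
\bibitem{Kuznetsov} A.~Kuznetsov, \emph{A simple counterexample to the Jordan--H\"older
property for derived categories}, arXiv:1304.0903.
\bibitem{Lefevre} K.~Lef\`evre-Hasegawa, \emph{Sur les $A_\infty$-cat\'egories}, Ph.D.
thesis, Universit\'e Paris 7, 2003.
\bibitem{MR} C.~Manolescu and N.~Rozenblyum, \emph{Undecidability problems for semifree DG
algebras}, arXiv:2605.08122.
\bibitem{NeemanChrom} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology
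\textbf{31} (1992), 519--532.
\bibitem{NeemanLoc} A.~Neeman, \emph{The connection between the $K$-theory localization
theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and
Ravenel}, Ann. Sci. \'Ecole Norm. Sup. \textbf{25} (1992), 547--566.
\bibitem{NRS} A.~Neeman, A.~Ranicki, and A.~Schofield, \emph{Representations of algebras as
universal localizations}, Math. Proc. Cambridge Philos. Soc. \textbf{136} (2004), 105--117.
\bibitem{Orlov} D.~Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG
categories}, Adv. Math. \textbf{302} (2016), 59--105.
\bibitem{RS} S.~Ragimov and T.~M. Schlank, \emph{The $\infty$-categorical reflection theorem
and applications}, arXiv:2207.09244.
\bibitem{Ringel} C.~M. Ringel, \emph{Representations of $K$-species and bimodules},
J. Algebra \textbf{41} (1976), 269--302.
\bibitem{Rotman} J.~J. Rotman, \emph{An introduction to the theory of groups}, 4th ed.,
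Springer, 1995.
\bibitem{SC} E.~S\k{a}siada and P.~M. Cohn, \emph{An example of a simple radical ring},
J. Algebra \textbf{5} (1967), 373--377.
\end{thebibliography}
\end{document}
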